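\documentclass[10pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\partial_t+v\cdot\nabla_x}
\allowdisplaybreaks

\begin{document}
\title{A Density Criterion for Large-Data Boltzmann Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an upper bound on the local density alone controls the cutoff Boltzmann equation with hard potentials on the three-dimensional torus, hard spheres included. The initial datum may be large and may contain vacuum. It is only required to lie in a weighted $L^\infty$ space, with a polynomial weight of order $m>5+\g$ or a stretched-exponential weight. As long as the density stays below $M$, the weighted norm stays below a constant that depends on $M$ and on the initial norm, but not on time. Hence the norm can blow up only if the density does, and a global dissipative solution with bounded density is unique and converges exponentially to equilibrium, with no loss in the weight. This replaces the weighted $L^1_vL^\infty_x$ criterion of He, Jiang, Kim, Lee and Park by a single macroscopic bound, which is also necessary.

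For hard spheres in one space dimension we show that the density bound always holds. In that case exponential convergence for large data is unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study nonnegative solutions $F(t,x,v)$ of the Boltzmann equation
\begin{equation}\label{BE}
(\Tr)F=Q(F,F)=Q^+(F,F)-\nu_FF,\qquad x\in\T^3=\R^3/\mathbb Z^3,\quad v\in\R^3 .
\end{equation}
The gain operator and the collision frequency are
\[
Q^+(f,g)(v)=\int_{\R^3}\int_{\Sp}B\,f(v')g(v_*')\,d\sigma dv_*,\qquad
\nu_f(v)=\int_{\R^3}\int_{\Sp}B\,f(v_*)\,d\sigma dv_*,
\]
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. The kernel is a cutoff hard potential:
\[
B=|v-v_*|^\g\,b(\cos\vartheta),\qquad \cos\vartheta=\frac{v-v_*}{|v-v_*|}\cdot\sigma,\qquad
0<\g\le1,\qquad 0<c_b\le b\le C_b .
\]
Hard spheres correspond to $\g=1$ and constant $b$. Replacing $b$ by its even part does not change $Q(F,F)$, so we take $b$ even. Then $Q^+$ is symmetric. Mass, momentum and energy are formally conserved, and we normalize them by
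\begin{equation}\label{normal}
\iint_{\T^3\times\R^3}(1,v,|v|^2)F_0\,dvdx=(1,0,3).
\end{equation}
The corresponding equilibrium is $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The relative entropy $H(F\mid\mu)=\iint F\log(F/\mu)$ is dissipated at the rate $\mathcal D(t)=\int_{\T^3}D(F(t,x,\cdot))\,dx$, where
\[
D(f)=\frac14\iiint B\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma dv_*dv .
\]

For spatially homogeneous data, well-posedness and exponential relaxation hold without any restriction on size \cite{Carleman,MW,Mouhot}. In the inhomogeneous problem they are known near equilibrium \cite{Ukai,Guo,GMM,Cao}, and for large amplitudes when suitable integral quantities are small \cite{DHWY}. For general data one has the renormalized solutions of DiPerna and Lions \cite{DL}, which come with no pointwise bounds. For the very hard potentials $\sqrt3<\g\le2$ in the whole space, Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} have constructed solutions whose density blows up in finite time. For $\g\le1$ the question of blow-up is open.

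This situation has led to conditional theories. Desvillettes and Villani \cite{DV} obtained relaxation from uniform smoothness, decay and positivity. Without cutoff, Imbert and Silvestre \cite{IS} derived smoothness from bounds on the local mass, energy and entropy, and for continuation the upper bounds on mass and energy suffice \cite{HST}. These arguments use the regularizing effect of grazing collisions, which the cutoff removes. Golding, Henderson and Silvestre \cite{GHS} gave a continuation criterion, valid also with cutoff, in terms of $\int\|\av v^{3+\g}F\|_{L^\infty}dt$.

The work closest to ours is that of He, Jiang, Kim, Lee and Park \cite{HJKLP}. They prove uniqueness and exponential convergence for global mild solutions of \eqref{BE} under the condition
\begin{equation}\label{old}
\sup_{t\ge0}\int_{\R^3}W(v)\sup_{x\in\T^3}F(t,x,v)\,dv<\infty ,
\end{equation}
with $W$ a stretched-exponential or polynomial weight. Since the supremum is inside the integral, \eqref{old} is not a condition on macroscopic fields. Lee \cite{Lee} then proved constructive entropy decay between a Gaussian lower bound and a polynomial upper bound. For the BGK model he showed that a bound on the density is enough. Finally, Zhu \cite{Zhu} proved that hard-sphere solutions in one space dimension are global, with weighted norms growing at most exponentially. His Lemma~4.1 also yields, in any space dimension, finite-time bounds when $\int\av vF\,dv$ is bounded.

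Here we prove the density criterion for the Boltzmann equation itself. We assume nothing about the local energy, the local entropy or the absence of vacuum.

\subsection{Main results}

We write $\av v=(1+|v|^2)^{1/2}$ and $\rho(t,x)=\int F(t,x,v)\,dv$. For a weight $w(v)$ we set $\|f\|_w=\|wf\|_{L^\infty}$, and we write $\|f\|_m$ when $w=\av v^m$.

\begin{definition}
A function $F\ge0$ is a \emph{mild solution} if, along almost every characteristic $s\mapsto(s,x+sv,v)$, both $Q^+(F,F)$ and $\nu_FF$ are locally integrable and \eqref{BE} holds in integrated form. It is \emph{dissipative} if
\begin{equation}\label{diss}
\iint\av v^2F(t)\,dvdx\le\iint\av v^2F_0\,dvdx\qquad\text{for a.e. }t .
\end{equation}
\end{definition}

This is the class used in \cite{HJKLP}. It contains the solutions constructed in \cite{DL}.

\begin{definition}
A weight is \emph{admissible} if it has one of the forms
\[
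w=\av v^m,\quad m>5+\g,\qquad\text{or}\qquad
w=\av v^\beta e^{\alpha|v|^\kappa},\quad \beta\in\R,\ \ \alpha>0,\ \ 0<\kappa<2 .
\]
\end{definition}

In the three theorems below, $w$ is admissible, and $F_0\ge0$ satisfies \eqref{normal} and $\|F_0\|_w\le A$.

\begin{theorem}\label{thm:main}
Let $F$ be a global dissipative mild solution with datum $F_0$, and suppose that
\begin{equation}\label{density}
\rho(t,x)\le M\qquad\text{for a.e. }(t,x).
\end{equation}
Then $F$ is the only dissipative mild solution with this datum. It conserves mass, momentum and energy, satisfies the entropy inequality, and
\begin{equation}\label{decay}
\|F(t)-\mu\|_w\le Ce^{-\lambda t},\qquad t\ge0 .
\end{equation}
The rate $\lambda>0$ depends only on $B$. The constant $C$ depends only on $B,w,A,M$.
\end{theorem}

Global existence need not be assumed in advance.

\begin{theorem}\label{thm:cont}
There are a maximal time $T^*\in(0,\infty]$ and a mild solution $F$ on $[0,T^*)$ for which $\|F(t)\|_w$ is locally bounded. Every dissipative mild solution with datum $F_0$ equals $F$ on $[0,T^*)$. If $T<T^*$ and $\rho\le M$ on $[0,T]\times\T^3$, then
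\[
\sup_{0\le t\le T}\|F(t)\|_w\le C(B,w,A,M),
\]
with a computable constant that does not depend on $T$. In particular, if $T^*<\infty$, then $\rho$ is unbounded on $[0,T^*)\times\T^3$.
\end{theorem}

In one space dimension the hypothesis can be removed altogether.

\begin{theorem}\label{thm:1d}
Consider hard spheres, and let $F_0$ depend only on $(x_1,v)\in\T\times\R^3$. Then $T^*=\infty$, and \eqref{decay} holds with $C$ depending only on $B,w,A$.
\end{theorem}

\begin{remark}
The solutions in \cite[Theorems 1.6, 1.14 and 1.18]{HJKLP} are dissipative and satisfy \eqref{density}, so Theorem~\ref{thm:main} contains the uniqueness and convergence statements of all three. It also improves their other hypotheses and conclusions. The range $1<\kappa<2$ becomes $0<\kappa<2$. The polynomial threshold, at least $11$ there, becomes $5+\g$. No initial lower profile is needed, no weight is lost, and $C$ depends on the solution only through $A$ and $M$. Theorem~\ref{thm:1d} replaces the exponentially growing bound of \cite{Zhu}, on the circle, by a uniform bound and exponential convergence.
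\end{remark}

\begin{remark}
Condition \eqref{density} follows from \eqref{decay}, so the two are equivalent. Some condition like \eqref{diss} is needed for uniqueness, since the homogeneous equation has solutions with constant mass and increasing energy \cite{Wennberg}.
\end{remark}

\begin{remark}
We do not prove that \eqref{density} always holds in three dimensions. We also do not know whether a bound on $\rho$ in $L^\infty_tL^p_x$ with finite $p$ suffices; for hard spheres the scale-invariant exponent is $p=3$. The value $5+\g$ is the threshold for the contraction in Lemma~\ref{lem:slow}, and we make no claim for smaller $m$. The constant in \eqref{decay} relies on one compactness argument, Lemma~\ref{lem:compact}.
\end{remark}

\subsection{Proof Strategy and Main Ideas}

Let $N$ be the supremum in time of $\|F(t)\|_m$. Let $\ell\le1$ be the best constant in $\nu_F\ge\ell\av v^\g$ after a short initial interval. We prove
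\begin{equation}\label{two}
\ell\ge c_\delta N^{-\delta}\quad\text{for every }\delta>0,\qquad\qquad N\le C\ell^{-p}\quad\text{for some }p .
\end{equation}
Taking $\delta=1/(2p)$ bounds $N$.

\subsubsection{A sublinear gain estimate}
In polar coordinates centered at $v$, the gain term is bounded by a pairing with the Funk transform. This gives $Q^+(F,F)\le C\rho^{1+\g/3}\|F\|_{L^\infty}^{1-\g/3}$, with no velocity moment on the right. It takes the place of \eqref{old} and of a local entropy bound.

\subsubsection{Lower bound for the collision frequency}
Condition \eqref{density} gives no upper bound for $\nu_F$. A hot region could therefore shield a point from incoming particles. But fast particles cross a small ball quickly. We deduce that a typical particle of speed $U$ meets an optical depth $O(1+U^{-2/3}\log N)$. Finite entropy dissipation guarantees that particles of any fixed speed $U$ are being produced. Taking $U$ large gives the first inequality in \eqref{two}.

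\subsubsection{Uniform weighted $L^\infty$ estimate}
Collisions between a fast and a slow particle are absorbed by the loss term. Collisions between two particles of speed about $R$ can defeat the damping only when $NR^{3-m}$ is comparable to $1$, up to powers of $\ell$. In that range we combine the total energy with one Duhamel step. This shows that the density of fast particles is small at every point, and gives the second inequality in \eqref{two}.

\subsection{Organization of the paper}

Section~2 treats uniqueness and Section~3 the gain operator. Sections~4 and~5 prove the two halves of \eqref{two}. Sections~6 and~7 establish relaxation, and Section~8 concludes. Local existence is proved in the appendix.

Pointwise inequalities hold almost everywhere. We take $A,M\ge1$, denote balls by $B_r$ or $B_r(v_0)$, and write $\|f\|_{L^1_2}=\iint\av v^2|f|$. Two elementary facts are used throughout. If $a,r\ge0$ and $c$ is a constant, then
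\begin{equation}\label{comp}
y'+ay\le ac+r\quad\Longrightarrow\quad y(t)\le\max\{y(s),c\}+\int_s^tr\qquad(t\ge s).
\end{equation}
If $\Psi\ge0$ is periodic, then
\begin{equation}\label{avg}
\fint_{B_R}\Psi(x-\tau u)\,du\le C\big(1+(R\tau)^{-3}\big)\|\Psi\|_{L^1(\T^3)} .
\end{equation}

\section{Uniqueness}

Fix $m>5+\g$. A mild solution on $[0,T]$ is called \emph{bounded} if $\sup_t\|F(t)\|_m<\infty$. In that case $B\av v^2FF_*$ is integrable, so mass, momentum and energy are conserved. The next lemma is Lu's weak--strong argument \cite{Lu}, also used in \cite{HJKLP}, with a source term added.

\begin{lemma}\label{lem:Lu}
Let $F$ be a mild solution with $\sup_t\|F(t)\|_m\le N$. Let $G\ge0$ be a mild solution of $(\Tr)G=Q(G,G)+e$ that has the same datum and satisfies \eqref{diss}. Then
\[
\|F(t)-G(t)\|_{L^1_2}\le2e^{CNt}\int_0^t\|e(s)\|_{L^1_2}\,ds .
\]
The same holds, with the same $C$, for the kernels $B^{(n)}=B\one_{|v-v_*|\le n}$.
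\end{lemma}

\begin{proof}
Put $Y=\|(F-G)_+\|_{L^1_2}$. By \eqref{diss} and the conservation laws for $F$, we have $\|F-G\|_{L^1_2}\le2Y$. With $P=FF_*-GG_*$, a check of the cases $F>G$ and $F\le G$ gives
\[
\one_{F>G}(P'-P)\le P'_+-P_++F|F_*-G_*| .
\]
Integrate against $B\av v^2$. The first two terms are integrable because $P_+\le FF_*$, and they cancel by the conservation of energy in a collision. The third is at most $CN\|F-G\|_{L^1_2}$, since $m>5+\g$. Hence $Y(t)\le\int_0^t(CNY+\|e\|_{L^1_2})$, and Gr\"onwall's lemma applies.
\end{proof}

We also recall the $H$-theorem in this class.

\begin{lemma}\label{lem:H}
Let $F$ be a bounded solution with \eqref{normal} and $\|F_0\|_m\le A$. Then
\[
H(F(t)\mid\mu)+\int_s^t\mathcal D\le H(F(s)\mid\mu)\qquad(s\le t).
\]
Consequently $\int_0^T\mathcal D\le H_0$ and $\iint F\log^+F\le H_0$, where $H_0$ depends only on $A$.
\end{lemma}

\begin{proof}
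Let $G=F+\e\mu$, so that $|\log G|\le C_\e\av v^2$. Put $P=FF_*$ and $\tilde P=GG_*$. Then
\[
\frac d{dt}\iint G\log G=-\frac14\int B\,(P'-P)\log(\tilde P'/\tilde P).
\]
We have $(P'-P)\log(\tilde P'/\tilde P)\ge-\tilde P-\tilde P'$, so Fatou's lemma gives the inequality as $\e\to0$. The two bounds follow from $F_0\le A$, from $H(F\mid\mu)\ge0$, and from the usual control of $\iint F\log^-F$ by the mass and energy.
\end{proof}

\section{Pointwise estimates for the gain operator}

In this section $f,g\ge0$ are functions of $v$. We use Carleman's representation \cite{Carleman,Silvestre}
\begin{equation}\label{Carleman}
Q^+(f,g)(v)=4\iint\delta\big((u-v)\cdot(z-v)\big)\,|u-z|^{\g-1}\,b(\cos\vartheta)\,f(u)g(z)\,dudz .
\end{equation}
On the support of the measure,
\[
|u-z|^2=|u-v|^2+|z-v|^2,\qquad |u|^2+|z|^2\ge|v|^2,\qquad |z-v|=|u-v|\tan(\vartheta/2).
\]
Let $I_\g(f,g)$ be the same integral with $4b$ replaced by $1$, so that $Q^+\le4C_bI_\g$.

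The first estimate is an endpoint form of the scale-invariant inequalities of He, Jiang, Kuo and Liang \cite{HJKL}. We give a direct proof. The polar coordinates in it are also used in \cite{Zhu}.

\begin{lemma}\label{lem:Funk}
For every $\g\in(0,1]$,
\[
I_\g(f,g)\le C\big(\|f\|_{L^1}\|g\|_{L^1}\big)^{\frac{3+\g}6}\big(\|f\|_{L^\infty}\|g\|_{L^\infty}\big)^{\frac{3-\g}6}.
\]
\end{lemma}

\begin{proof}
Write $u=v+r\omega$ and $z=v+r'\omega'$. Since $|u-z|^{\g-1}\le(rr')^{(\g-1)/2}$,
\begin{equation}\label{polar}
I_\g(f,g)(v)\le\iint_{\Sp\times\Sp}\delta(\omega\cdot\omega')\phi_f(\omega)\phi_g(\omega')\,d\omega d\omega',\qquad
\phi_f(\omega)=\int_0^\infty f(v+r\omega)r^{\frac{1+\g}2}dr .
\end{equation}
The double integral is at most $C\|\phi_f\|_{L^{3/2}}\|\phi_g\|_{L^{3/2}}$, because the Funk transform maps $L^{3/2}(\Sp)$ to $L^3(\Sp)$. Indeed, the planar Radon transform maps $L^{3/2}(\R^2)$ to $L^3(\mathbb S^1\times\R)$ by \cite{OS}. On each of finitely many small caps, central projection sends great circles to lines and distorts the measures by bounded factors.

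Put $s=(3+\g)/6$. Splitting the radial integral at $r_0$ and optimizing in $r_0$ gives
\[
\phi_f(\omega)\le2\|f\|_{L^\infty}^{1-s}\Big(\int_0^\infty f(v+r\omega)r^2dr\Big)^s .
\]
Thus $\|\phi_f\|_{L^{1/s}}\le2\|f\|_{L^\infty}^{1-s}\|f\|_{L^1}^s$. Since $1/s\ge3/2$, the lemma follows.
\end{proof}

The absorption of slow--fast collisions by the loss term is a known device; see \cite{GMM,Cao} and \cite[Section~8.3]{HJKLP}. For hard spheres, the next lemma is part of \cite[Lemma~4.1]{Zhu}.

\begin{lemma}\label{lem:slow}
Let $m>5+\g$. There are $\theta<1$, $\e\in(0,\frac14)$ and $R_0\ge1$ with the following property. If $|v|\ge R_0$ and $f$ is supported in $\{|u|\le\e|v|\}$, then
\[
2\av v^mQ^+(f,g)(v)\le\theta\,\nu_f(v)\,\|g\|_m .
\]
\end{lemma}

\begin{proof}
Fix $u$ in the support of $f$ and put $d=|u-v|\ge(1-\e)|v|$. Let $E$ be the plane through $v$ orthogonal to $u-v$. On $E$ we have $|z-u|=d/\cos(\vartheta/2)$ and $|z|\ge(1-2\e)|z-u|$. The area element is $\pi d^2\sin(\vartheta/2)\cos^{-3}(\vartheta/2)\,d\vartheta$. As $b$ is even,
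\[
\frac8d\int_Eb\,|u-z|^{\g-1-m}dz
=d^{\g-m}\int_{\Sp}b\,\Big(\cos^{m-3-\g}\frac\vartheta2+\sin^{m-3-\g}\frac\vartheta2\Big)d\sigma
=:\theta_m\,d^{\g-m}\int_{\Sp}b\,d\sigma .
\]
Here $\theta_m<1$, because $m-3-\g>2$. By \eqref{Carleman}, the claim holds with
\[
\theta=\theta_m(1-2\e)^{-m}(1-\e)^{-m}(\av{R_0}/R_0)^m .
\]
This is less than $1$ when $\e$ is small and $R_0$ is large.
\end{proof}

Next we put stretched-exponential weights in a convenient form. Set $m_\kappa=4+4/(2-\kappa)$, so that $m_\kappa>6$. Then $\av v^\beta e^{\alpha|v|^\kappa}$ is comparable to $\av v^{m_\kappa}e^{h(|v|^2)}$, where
\begin{equation}\label{h}
h\text{ is concave and nondecreasing},\qquad 0\le h(y)\le C_hy^{\kappa/2}.
\end{equation}
To see this, take $h(y)=\alpha y^{\kappa/2}+\frac12(\beta-m_\kappa)\log(1+y)$ for $y\ge y_0$, with $y_0$ large, and let $h$ be linear on $[0,y_0]$ with $h(0)=0$. From now on we use this equivalent weight.

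\begin{lemma}\label{lem:bilinear}
Let $w=\av v^m$ with $m>5+\g$, or let $w=\av v^{m_\kappa}e^{h(|v|^2)}$ with \eqref{h}. There are $\theta<1$ and $C$, depending on $h$ only through $C_h$ and $\kappa$, such that for all $v$
\begin{equation}\label{bil}
2wQ^+(f,g)\le\theta\big(\nu_f\|g\|_w+\nu_g\|f\|_w\big)+C\|f\|_w\|g\|_w .
\end{equation}
For polynomial weights we also have
\begin{equation}\label{bilmu}
2\av v^mQ^+(\mu,g)\le(\theta\nu_\mu+C)\|g\|_m ,
\end{equation}
and \eqref{bil} holds with the same constants when $Q^+$ and $\nu$ are defined with $B^{(n)}$.
\end{lemma}

\begin{proof}
For bounded $v$, all claims follow from Lemma~\ref{lem:Funk}. So let $|v|$ be large.

Suppose that $w=\av v^m$. Split $f=f^<+f^>$ and $g=g^<+g^>$ at the radius $\e|v|$. Then $Q^+(f^<,g^<)(v)=0$. Lemma~\ref{lem:slow} for the mixed terms and Lemma~\ref{lem:Funk} for $Q^+(f^>,g^>)$ give
\[
2\av v^mQ^+(f,g)\le\theta\big(\nu_f\|g\|_m+\nu_g\|f^>\|_m\big)+C|v|^{3+\g-m}\|f\|_m\|g\|_m .
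\]
This proves \eqref{bil}. It also proves \eqref{bilmu}, since $\nu_g\|\mu^>\|_m\le C\|g\|_m$. For $B^{(n)}$, the constraint $|u-z|\le n$ in \eqref{Carleman} implies $|u-v|\le n$, so Lemma~\ref{lem:slow} remains true.

Now let $w=\av v^m\psi$, with $m=m_\kappa$ and $\psi=e^{h(|v|^2)}$. Since $h$ is subadditive, $\psi(v)\le\psi(u)\psi(z)$ in \eqref{Carleman}. Put $\eta=(2-\kappa)/4$. If $|u|\le|v|^\eta$, then $|z|^2\ge|v|^2/2$, and concavity gives
\[
h(|v|^2)-h(|z|^2)\le|u|^2\,\frac{h(|z|^2)}{|z|^2}\le C|v|^{-2\eta}.
\]
Split $f=f_1+f_2$ and $g=g_1+g_2$ at the radius $|v|^\eta$. Then
\[
\psi Q^+(f,g)\le e^{C|v|^{-2\eta}}\big(Q^+(f_1,\psi g)+Q^+(\psi f,g_1)\big)+Q^+(\psi f_2,\psi g_2).
\]
Apply Lemma~\ref{lem:slow} to the first two terms, and the polynomial case to the third. Since $\eta(m-4)=1$, we have
\[
\nu_{\psi f_2}(v)\le C|v|^{\g+\eta(3+\g-m)}\|f\|_w\le C\|f\|_w ,
\]
and the same holds for $g$. This gives \eqref{bil} with a slightly larger $\theta<1$.
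\end{proof}

\section{Macroscopic lower bounds}

\subsection{Spreading by entropy dissipation}

Let $q[f](v)=\iint f(v')f(v_*')\,d\sigma dv_*$ be the gain term with kernel $1$. We need a simple case of the smoothing theorem of Lions \cite{Lions}; see also \cite{BD}.

\begin{lemma}\label{lem:smooth}
If $0\le f\le\av v^{-4}$, then $\|\nabla q[f]\|_{L^2}\le C$.
\end{lemma}

\begin{proof}
Write $v,v_*=y\pm r\omega$ in the weak form of $q[f]$. This gives
\[
\widehat{q[f]}(\xi)=4\pi\int_0^\infty\widehat{\phi_r}(\xi)\frac{\sin r|\xi|}{r|\xi|}\,dr,\qquad
\phi_r(y)=8r^2\int_{\Sp}f(y+r\omega)f(y-r\omega)\,d\omega .
\]
One of the two numbers $|y\pm r\omega|$ is at least $r$, so $\|\phi_r\|_{L^2}\le Cr^2\av r^{-4}$. Hence $\||\xi|\widehat{q[f]}\|_{L^2}\le C\int_0^\infty r\av r^{-4}dr$.
\end{proof}

The next lemma spreads positivity in $v$ at a single point $(t,x)$. The use of finite dissipation for this purpose is in the spirit of \cite{Lions}. Step~2 combines the spreading estimate of Pulvirenti and Wennberg \cite{PW} with the small-hole idea of \cite[Section~3]{HJKLP}.

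\begin{lemma}\label{lem:spread}
Given $a,M,\Lambda,U>0$, there is $c>0$ with the following property. If $f\ge0$ satisfies
\[
\int f\,dv\le M,\qquad D(f)\le\Lambda,\qquad|\{v\in B_4:f(v)\ge a\}|\ge a,
\]
then $Q^+(f,f)\ge c$ at every point of $B_U$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $f\ge a_1>0$ on a set $E\subset B_R$, and let $\eta>0$. We claim that
\begin{equation}\label{transfer}
\int_{\{f<a_2\}}q[\one_E]\,dv\le\eta\qquad\text{for some }a_2=a_2(B,R,a_1,\eta,M,\Lambda)>0 .
\end{equation}
The integral is the measure of the set of $(v,v_*,\sigma)$ with $v,v_*\in E$ and $f(v')<a_2$. The triples with $|v-v_*|<r$ have measure at most $CR^3r^3$. Those with $f(v_*')>L$ have measure at most $\|q[\one_E]\|_{L^\infty}M/L\le CR^3M/L$. Fix $r$ and $L$ so that both bounds are below $\eta/3$. If $a_2L\le a_1^2/2$, then on the remaining triples the integrand of $D(f)$ is at least $\frac18c_br^\g a_1^2\log\big(a_1^2/(a_2L)\big)$. Their measure is therefore below $\eta/3$ when $a_2$ is small.

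\emph{Step 2.} There are $\eta_*,c_*>0$, depending only on $B$, with the following property. If $E\subset B_r(v_0)$ and $|B_r(v_0)\setminus E|\le\eta_*|B_r|$, then
\begin{equation}\label{hole}
Q^+(\one_E,\one_E)\ge c_*r^{3+\g}\quad\text{and}\quad q[\one_E]\ge c_*r^3\qquad\text{on }B_{6r/5}(v_0).
\end{equation}
By scaling, take $v_0=0$ and $r=1$. Since $6/5<\sqrt2$, the function $Q^+(\one_{B_1},\one_{B_1})$ has a positive lower bound on $B_{6/5}$ \cite[Lemma~3.2]{PW}. Removing $B_1\setminus E$ costs at most $2Q^+(\one_{B_1},\one_{B_1\setminus E})\le C\eta_*^{1/2}$, by Lemma~\ref{lem:Funk}. This gives the first bound. The second follows because $Q^+(\one_E,\one_E)\le2C_b\,q[\one_E]$.

\emph{Step 3.} Let $E=\{f\ge a\}\cap B_4$ and $q=q[\one_E]$. Then $q$ is supported in $B_6$ and $\int q\ge4\pi a^2$. By Lemma~\ref{lem:smooth}, $\|\nabla q\|_{L^1}\le C$. For $r\le1$ define
\[
\bar q(v_0)=\fint_{B_r(v_0)}q,\qquad o(v_0)=\fint_{B_r(v_0)}|q-\bar q(v_0)| .
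\]
These functions are supported in $B_7$. Moreover $\int\bar q=\int q$ and $\int o\le Cr$. Hence, for a small $r=r(a,\eta_*)$, some $v_0\in B_7$ satisfies
\[
\bar q(v_0)-4o(v_0)/\eta_*\ge2\pi a^2/|B_7| .
\]
By Markov's inequality, $q\ge\pi a^2/|B_7|$ on $B_r(v_0)$, except on a fraction $\eta_*/2$ of that ball. Step~1 now gives a controlled positive lower bound for $f$ on $B_r(v_0)$, except on a fraction $\eta_*$.

\emph{Step 4.} Suppose that such a lower bound holds on one ball. By \eqref{hole} and \eqref{transfer}, a smaller controlled lower bound holds on the concentric ball that is $6/5$ times larger, again except on a fraction $\eta_*$. After a controlled number of steps the ball contains $B_U$. The first bound in \eqref{hole} finishes the proof.
\end{proof}

\subsection{Optical depth}

Until the end of Section~5, $F$ is a bounded solution on $[0,T]$ such that \eqref{normal} holds, $\|F_0\|_m\le A$ and $\rho\le M$. We set
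\[
N=\max\Big\{2,\ \sup_{0\le t\le T}\|F(t)\|_m\Big\}.
\]
Constants may depend on $B,m,A,M$, but never on $N$ or $T$. The proof of the next lemma is related to the moment lemmas of Lions and Perthame \cite{LP}.

\begin{lemma}\label{lem:depth}
Let $U\ge1$ and $2/U\le t\le T$. Then, with $C$ independent of $U$,
\[
\fint_{B_U}\int_0^{2/U}\nu_F(t-\tau,x-\tau u,u)\,d\tau du\le C\big(1+U^{-2/3}\log N\big).
\]
\end{lemma}

\begin{proof}
Put $j=\int|z|F\,dz$. For $|u|\le U$ we have $\nu_F(\cdot,\cdot,u)\le C(UM+j)$. The term $UM$ contributes at most $C$. Since $j\le CN$, the contribution of $j$ from $\tau\le1/N$ is also at most $C$. We cover the remaining values of $\tau$ by at most $C\log N$ intervals $[\tau_*/2,\tau_*]$ with $\tau_*\le2/U$.

Fix one of them. Put $r=U\tau_*\le2$ and $J=[t-\tau_*,t]$, and extend $F$ periodically in $x$. It suffices to prove
\begin{equation}\label{onescale}
r^{-3}\int_J\int_{B_r(x)}j(s,y)\,dyds\le CU^{-2/3}.
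\end{equation}
Let $0<\eta\le1$. The velocities $|z|\le\eta/\tau_*$ contribute at most $CM\eta$ to the left side.

Consider a particle moving freely with velocity $z$. During $J$ it spends a time at most $Cr(|z|^{-1}+\tau_*)$ in the periodic copies of $B_r(x)$, counted with multiplicity. We drop the loss term in the mild formulation and obtain
\[
\int_J\int_{B_r(x)}F(s,y,z)\,dyds\le Cr\big(|z|^{-1}+\tau_*\big)\Big[\int_{\T^3}F(t-\tau_*,y,z)\,dy+\int_J\int_{\T^3}Q^+(F,F)(s,y,z)\,dyds\Big].
\]
For $|z|\ge\eta/\tau_*$, the factor in front is at most $Cr\tau_*/\eta$. Energy conservation, \eqref{density} and $\g\le1$ give
\[
\iint_{|z|\ge\eta/\tau_*}|z|F\le\frac{3\tau_*}\eta,\qquad
\iint|z|Q^+(F,F)\le C\int_{\T^3}\rho\int\av v^2F\,dvdy\le CM .
\]
Thus the velocities $|z|\ge\eta/\tau_*$ contribute at most $Cr^{-2}\tau_*^2\eta^{-2}=C(U\eta)^{-2}$. The choice $\eta=U^{-2/3}$ proves \eqref{onescale}.
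\end{proof}

\subsection{Lower bound for the collision frequency}

\begin{proposition}\label{prop:lower}
For all $\delta,t_1>0$ there is $c=c(B,m,A,M,\delta,t_1)>0$ such that
\[
\rho(t,x)\ge cN^{-\delta},\qquad\nu_F(t,x,v)\ge cN^{-\delta}\av v^\g\qquad\text{for }t_1\le t\le T .
\]
\end{proposition}

\begin{proof}
At any time $s$, the mass carried by $\{|v|>4\}$ is at most $3/16$. By Lemma~\ref{lem:H}, the mass carried by $\{F>L\}$ is at most $1/4$ for some $L=L(A)$. The mass carried by $\{|v|\le4,\ F<a\}$ is at most $a|B_4|$. Hence, for small $a$, the set $\{|v|\le4,\ a\le F\le L\}$ has measure at least $1/(4L)$. Decreasing $a=a(A)$, we obtain
\begin{equation}\label{bulk}
|\Omega_s|\ge a,\qquad\text{where }\ \Omega_s=\big\{y\in\T^3:|\{v\in B_4:F(s,y,v)\ge a\}|\ge a\big\}.
\end{equation}

Let $U\ge\max\{1,2/t_1\}$, and define
\[
\mathcal G=\big\{(s,y):\ t-2/U\le s\le t-1/U,\quad y\in\Omega_s,\quad D(F(s,y,\cdot))\le2H_0U/a\big\}.
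\]
By \eqref{bulk} and Lemma~\ref{lem:H}, $|\mathcal G|\ge a/(2U)$. By Lemma~\ref{lem:spread}, $Q^+(F,F)\ge c_U>0$ on $\mathcal G\times B_U$. Put
\[
g(u)=U\int_{1/U}^{2/U}\one_{\mathcal G}(t-\tau,x-\tau u)\,d\tau\in[0,1].
\]
For these $\tau$, the ball $B_{U\tau}(x)$ has radius between $1$ and $2$, so it covers the torus. Therefore $\fint_{B_U}g\ge2a'$, where $a'=a/(4|B_2|)$ does not depend on $U$. It follows that $g\ge a'$ on at least a fraction $a'$ of $B_U$.

Let $d$ be the right side in Lemma~\ref{lem:depth}. The inner integral in that lemma exceeds $2d/a'$ on at most a fraction $a'/2$ of $B_U$. So there is a set $E\subset B_U$ with $|E|\ge a'|B_U|/2$ on which Duhamel's formula gives
\[
F(t,x,u)\ge e^{-2d/a'}\,\frac{a'c_U}U\ge c_U'\,N^{-CU^{-2/3}} .
\]
Here $C$ does not depend on $U$. Choose $U$ so large that $CU^{-2/3}\le\delta$. Since $\int_E|v-u|^\g du\ge c(U,a')\av v^\g$, both bounds follow.
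\end{proof}

\section{Uniform $L^\infty$ estimate}

By Proposition~\ref{prop:local} and Lemma~\ref{lem:Lu}, there is $t_0=t_0(B,m,A)>0$ such that $\|F(t)\|_m\le2A$ for $t\le t_0$. We may assume that $T>t_0$.

\subsection{Polynomial weights}

\begin{proposition}\label{prop:upper}
Suppose that $\nu_F\ge\ell\av v^\g$ on $[t_0,T]$ for some $\ell\in(0,1]$. Then $N\le C\ell^{-p}$, where $p=54m/\g$.
\end{proposition}

\begin{proof}
\emph{Step 1. The unweighted bound.} Let $K=\max\{1,\|F\|_{L^\infty}\}$, with the norm taken over all variables. Lemma~\ref{lem:Funk} gives $Q^+(F,F)\le CK^{1-\g/3}$. By \eqref{comp}, $K\le\max\{2A,C\ell^{-1}K^{1-\g/3}\}$. Hence
\begin{equation}\label{K}
K\le C\ell^{-3/\g}.
\end{equation}

\emph{Step 2. The gain term on a shell.} Take $\theta,\e,R_0$ from Lemma~\ref{lem:slow}, and put
\[
\varrho_R(t,x)=\int_{|u|>R}F\,du,\qquad Z_R=NR^{3-m}.
\]
Let $R\ge R_0$ and $R\le|v|\le2R$. Split $F=F^<+F^>$ at the radius $\e R$, and write $\varrho=\varrho_{\e R}$ and $Z=Z_R$. Then $F^>\le CNR^{-m}$ and $\varrho\le\min\{M,CZ\}$. At the velocity $v$ we have $Q^+(F,F)=2Q^+(F^<,F^>)+Q^+(F^>,F^>)$. Lemmas~\ref{lem:slow} and~\ref{lem:Funk} give
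\begin{align}
2Q^+(F^<,F^>)&\le\theta\nu_{F^<}N\av v^{-m}\le CNR^{\g-m},\label{sf}\\
Q^+(F^>,F^>)&\le CNR^{\g-m}\varrho\,(\varrho/Z)^{\g/3}\le CNR^{\g-m}\varrho .\label{ff}
\end{align}
In the mixed term, $|u-z|\ge|u-v|\ge R/2$ in \eqref{Carleman}. So Lemma~\ref{lem:Funk}, applied to $I_1$, also gives
\[
Q^+(F^<,F^>)\le CR^{\g-1}K^{1/3}\varrho^{2/3}(NR^{-m})^{1/3}
=CNR^{\g-m}\,K^{1/3}Z^{-2/3}R\,\varrho^{2/3}.
\]
Altogether,
\begin{equation}\label{Psi}
Q^+(F,F)(t,x,v)\le CNR^{\g-m}\min\{1,\Psi(t,x)\},\qquad\Psi=K^{1/3}Z^{-2/3}R\,\varrho^{2/3}+\varrho .
\end{equation}
Energy conservation gives $\int\varrho\,dx\le CR^{-2}$. By H\"older's inequality,
\[
\|\Psi(t)\|_{L^1(\T^3)}\le\xi:=CK^{1/3}(1+Z^{-2/3})R^{-1/3}.
\]

\emph{Step 3. The density of fast particles.} Insert \eqref{Psi} in Duhamel's formula from time $t_0$, integrate over the shell, and use \eqref{avg}. For $t\ge t_0$ we get
\begin{align*}
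\int_{R\le|v|\le2R}F(t,x,v)\,dv
&\le CR^{3-m}+CZ\int_0^\infty R^\g e^{-\ell R^\g\tau}\min\big\{1,\xi+\xi(R\tau)^{-3}\big\}\,d\tau\\
&\le CR^{3-m}+CZ\big(\ell^{-1}+R^{\g-1}\big)\xi^{1/3}\\
&\le C\ell^{-1}K^{1/9}(1+Z)R^{-1/9}.
\end{align*}
Since $Z_R$ decreases in $R$, we may sum over dyadic shells. Thus
\begin{equation}\label{fast}
\varrho_R(t,x)\le C\ell^{-1}K^{1/9}(1+Z_R)R^{-1/9}\qquad(R\ge R_0,\ t\ge t_0).
\end{equation}

\emph{Step 4. Conclusion.} Let $R=|v|\ge R_0/\e$ and $t\ge t_0$. By \eqref{sf} and \eqref{ff},
\[
\av v^mQ^+(F,F)\le N\big(\theta\nu_F+\av v^\g\mathcal E\big),\qquad\mathcal E\le C\min\{Z^{-\g/3},\varrho_{\e R}\}.
\]
We claim that $\mathcal E\le\frac12(1-\theta)\ell$ if $N\ge C_2\ell^{-p}$, with $C_2$ large. This is clear when $Z\ge C_1\ell^{-3/\g}$, with $C_1$ large. Otherwise $R^{m-3}=N/Z\ge N\ell^{3/\g}/C_1$, so $R\ge(C_2/C_1)^{1/(m-3)}\ell^{-54/\g}$. Then \eqref{K} and \eqref{fast} give
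\[
\mathcal E\le C\ell^{-5/\g}R^{-1/9}\le C\,C_2^{-\frac1{9(m-3)}}\,\ell ,
\]
where $C$ does not depend on $C_2$. The claim follows.

Suppose therefore that $N\ge C_2\ell^{-p}$. Then $\av v^mQ^+(F,F)\le\frac12(1+\theta)N\nu_F$ for $|v|\ge R_0/\e$. We apply \eqref{comp} for these velocities, and use $F\le K$ for the others. This gives
\[
N\le\max\{2A,\tfrac12(1+\theta)N,CK\}.
\]
Hence $N\le C\ell^{-3/\g}$. In either case $N\le C\ell^{-p}$.
\end{proof}

\begin{proposition}\label{prop:uniform}
We have $N\le C(B,m,A,M)$. For every $t_1>0$ there is $\ell=\ell(B,m,A,M,t_1)>0$ such that $\nu_F\ge\ell\av v^\g$ on $[t_1,T]$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:lower} with $\delta=1/(2p)$ and Proposition~\ref{prop:upper} give $N\le CN^{1/2}$. The second statement then follows from Proposition~\ref{prop:lower}.
\end{proof}

\subsection{Stretched-exponential weights}

\begin{proposition}\label{prop:stretched}
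Let $m=m_\kappa$ and $w=\av v^me^{h(|v|^2)}$ with \eqref{h}. If $\|F_0\|_w\le A$, then $\sup_{[0,T]}\|F(t)\|_w\le C(B,w,A,M)$.
\end{proposition}

\begin{proof}
For $\eta>0$ and $L\ge0$ put
\[
h_L(y)=\min\{h(y),\eta y,L\},\qquad w_L=\av v^me^{h_L(|v|^2)},\qquad\Phi(L)=\sup_{[0,T]}\|F(t)\|_{w_L}.
\]
The function $\Phi$ is finite and continuous, and $\Phi(0)\le N$. Each $h_L$ satisfies \eqref{h} with the same $C_h$. So \eqref{bil} gives, uniformly in $\eta$ and $L$,
\[
w_LQ^+(F,F)\le\Phi\,(\theta\nu_F+C_0\Phi).
\]

Let $\Lambda=2\max\{A,N\}$. Choose $t_1$ with $2C_0\Lambda t_1\le\frac12(1-\theta)$, and take $\ell$ from Proposition~\ref{prop:uniform}. Next choose $R$ with $2C_0\Lambda\le\frac12(1-\theta)\ell R^\g$, and finally $\eta$ with $e^{\eta R^2}\le2$.

Assume that $\Phi=\Phi(L)\le2\Lambda$. For $t\le t_1$, \eqref{comp} gives $w_LF\le\max\{A,\theta\Phi\}+\frac12(1-\theta)\Phi$. For $t\ge t_1$ and $|v|\ge R$, we have $w_LQ^+(F,F)\le\frac12(1+\theta)\Phi\nu_F$, and \eqref{comp} applies again. For $|v|\le R$, we have $w_LF\le2N$. Therefore
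\[
\Phi\le\max\{A+\tfrac12\Phi,\ \tfrac12(1+\theta)\Phi,\ 2N\},
\]
and so $\Phi\le\Lambda$. By continuity, $\Phi(L)\le\Lambda$ for every $L$. Let $L\to\infty$, and note that $\min\{h(y),\eta y\}\ge h(y)-C$ because $\kappa<2$.
\end{proof}

\section{Entropy decay}

The following lemma is the classical compactness argument of \cite{Desvillettes,Lions}, made uniform over a class of solutions. The rigidity step is taken from \cite[Lemma~4.3]{HJKLP}. For $m>7$, and under a Gaussian lower bound, an explicit rate is given in \cite{Lee}.

\begin{lemma}\label{lem:compact}
Given $N,\ell,\eta>0$, there is $d>0$ with the following property. If a mild solution on $[0,1]$ satisfies \eqref{normal}, $\|F(t)\|_m\le N$, $\nu_F\ge\ell$ and $\int_0^1\mathcal D\le d$, then $H(F(1)\mid\mu)\le\eta$.
\end{lemma}

\begin{proof}
Suppose that $F_n$ are counterexamples with $d=1/n$. Since $(y-y')^2\le(y+y')(y-y')\log(y/y')$ for $y,y'>0$, the Cauchy--Schwarz inequality gives
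\begin{equation}\label{defect}
\int B\,|F_n'F_{n*}'-F_nF_{n*}|\,d\sigma dv_*dvdxdt\longrightarrow0 .
\end{equation}
Along a subsequence, $F_n$ converges weakly-$*$ to some $G$. By \eqref{defect}, $G$ solves the free transport equation.

Both $F_n$ and $Q(F_n,F_n)$ are bounded in $L^2$, by \eqref{bil}. The averaging lemma \cite{GLPS} then shows that $\int F_n\psi\,dv$ converges in $L^2_{\rm loc}$ for each $\psi\in C_c^\infty(\R^3)$. We pass to a further subsequence, using a countable dense set of $\psi$. For a.e.\ $(t,x)$, the functions $f_n=F_n(t,x,\cdot)$ then converge weakly in $L^1$ to $g=G(t,x,\cdot)$, and
\[
\iiint|f_n'f_{n*}'-f_nf_{n*}|\,d\sigma dv_*dv\longrightarrow0 .
\]
We could drop the factor $B$ here because $b\ge c_b$ and the region $|v-v_*|<r$ contributes $O(r^3)$.

Fix such a point. Since $f_n\otimes f_n\rightharpoonup g\otimes g$, we get $g'g_*'=gg_*$. Since $\nu_g\ge\ell$, the function $g$ is not zero, so it is a Maxwellian \cite{CIP}. Moreover $4\pi f_n\int f_n-q[f_n]\to0$ in $L^1$, and $q[f_n]$ is precompact in $L^1_{\rm loc}$ by Lemma~\ref{lem:smooth}. Hence $f_n\to g$ in $L^1$. By dominated convergence, $F_n\to G$ in $L^1$.

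For almost every pair of times $s\ne t$, we have $G(t,x,v)=G(s,y,v)$ with $y=x-(t-s)v$. The point $y\in\T^3$ is unchanged when $v$ is translated by $(t-s)^{-1}\mathbb Z^3$. So, for a.e.\ $(x,y)$, the quadratic polynomials $\log G(t,x,\cdot)$ and $\log G(s,y,\cdot)$ agree on a translated lattice, and are therefore equal. Thus $G$ does not depend on $x$, and \eqref{normal} gives $G=\mu$.

Dominated convergence now gives $\int_0^1H(F_n(t)\mid\mu)\,dt\to0$. This contradicts $H(F_n(1)\mid\mu)>\eta$ and the monotonicity of the entropy.
\end{proof}

Put $f=F-\mu$, $\bar F=\frac12(F+\mu)$ and $\bar\nu=\nu_{\bar F}$. Then $\bar\nu\ge\frac12\nu_\mu\ge c\av v^\g$, and
\begin{equation}\label{feq}
(\Tr+\bar\nu)f=\Sigma:=2Q^+(f,\bar F)-\nu_f\bar F .
\end{equation}
The next proof is a double Duhamel iteration, as in \cite{Guo,DHWY}.

\begin{proposition}\label{prop:small}
Let $F$ be a global solution, bounded on each finite interval, with \eqref{normal}, \eqref{density} and $\|F_0\|_m\le A$. Then $H(F(t)\mid\mu)\to0$ and $\|f(t)\|_{L^\infty}\to0$, at a rate that depends only on $B,m,A,M$.
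\end{proposition}

\begin{proof}
By Proposition~\ref{prop:uniform}, Lemma~\ref{lem:compact} applies to each interval $[j,j+1]$, $j\ge1$, on which the dissipation is at most $d$. By Lemma~\ref{lem:H}, at most $H_0/d$ of these intervals fail the condition. Since the entropy is monotone, it tends to zero at a uniform rate.

Put $\phi(t,x)=\int|f|\,dv$, so that $\phi\le C$. By the Csisz\'ar--Kullback--Pinsker inequality, for each $\eta\in(0,1)$ there is a controlled time $T_\eta$ such that $\|\phi(t)\|_{L^1}\le\eta$ for $t\ge T_\eta$. Lemma~\ref{lem:Funk} and the bound $\int\av v|f|\,dv\le C\phi^{1/2}$ give $|\Sigma|\le C\phi^{1/2}$. Hence, for $t\ge s$,
\begin{equation}\label{fD}
|f(t,x,v)|\le Ce^{-c(t-s)}+C\int_0^{t-s}e^{-c\tau}\phi^{1/2}(t-\tau,x-\tau v)\,d\tau .
\end{equation}
Take $s=T_\eta$ and integrate over $B_R$, with $R\ge1$. By \eqref{avg}, the average of $\phi^{1/2}$ in $v$ is at most $C\min\{1,\eta(1+\tau^{-3})\}^{1/2}$. Therefore
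\[
\phi(t,x)\le CR^{3-m}+CR^3\big(e^{-c(t-T_\eta)}+\eta^{1/3}\big).
\]
Choosing first $R$, then $\eta$, then $t$, we see that $\|\phi(t)\|_{L^\infty}\to0$ at a uniform rate. A second use of \eqref{fD} finishes the proof.
\end{proof}

\section{Exponential convergence to global equilibrium}

Let $\mathcal Kg=2Q^+(\mu,g)-\mu\nu_g$, and let $\mathcal S(t)$ be the solution operator of the linearized equation $(\Tr+\nu_\mu-\mathcal K)g=0$. Let $\Pi$ be the projection onto $\operatorname{span}\{\mu,v\mu,|v|^2\mu\}$ that preserves total mass, momentum and energy. It commutes with $\mathcal S(t)$. We use the classical linear decay estimate: there is $\lambda_0=\lambda_0(B)>0$ such that
\begin{equation}\label{linear}
\|\mathcal S(t)(g-\Pi g)\|_X\le Ce^{-\lambda_0t}\|g\|_X,\qquad\|g\|_X:=\|\av v^5\mu^{-1/2}g\|_{L^\infty}.
\end{equation}
It goes back to \cite{Ukai}. For the $L^\infty$ form see \cite{Guo,DHWY} and \cite[Proposition~7.5]{HJKLP}. We fix
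\[
\lambda=\tfrac12\min\{\lambda_0,\inf\nu_\mu\},\qquad[g]_w=\sup_{0\le t\le T}e^{\lambda t}\|g(t)\|_w ,
\]
where $T<\infty$ is arbitrary. The next proof follows the splitting method of \cite{GMM}.

\begin{proposition}\label{prop:pert}
Let $k>5+\g$. There is $\eta_0=\eta_0(B,k)>0$ with the following property. If $F=\mu+f$ is a global mild solution with \eqref{normal} and $\sup_t\|f(t)\|_k\le\eta_0$, then $\|f(t)\|_k\le Ce^{-\lambda t}\|f(0)\|_k$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bilinear},
\begin{equation}\label{Kbound}
\av v^k|\mathcal Kg|\le(\theta\nu_\mu+C)\|g\|_k,\qquad\av v^k|Q(f,f)|\le C\nu_\mu\|f\|_k^2 .
\end{equation}
Fix $\theta'\in(\theta,1)$. Choose $R$ so that $\theta\nu_\mu+C\le\theta'(\nu_\mu-\lambda)$ for $|v|>R$, and let $\chi=\one_{|v|\le R}$. Consider the linear problem
\[
(\Tr+\nu_\mu)f_1=(1-\chi)\mathcal Kf_1+Q(f,f),\qquad f_1(0)=f(0).
\]
By \eqref{comp}, its Duhamel map is a contraction of ratio $\theta'$ for the norm $[\,\cdot\,]_k$. Since $\nu_\mu\le2(\nu_\mu-\lambda)$, the solution satisfies $[f_1]_k\le C\|f(0)\|_k+C\eta_0[f]_k$.

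The function $f_2=f-f_1$ solves the linearized equation with zero datum and source $\chi\mathcal Kf_1$. Solutions of this problem with locally bounded $\|\cdot\|_k$ are unique, because by \eqref{Kbound} and \eqref{comp} its Duhamel map has norm at most $\theta+Ct<1$ on short intervals. Hence
\[
f_2(t)=\int_0^t\mathcal S(t-s)\chi\mathcal Kf_1(s)\,ds .
\]
We have $\|\chi\mathcal Kf_1\|_X\le C\|f_1\|_k$, so \eqref{linear} gives $[f_2-\Pi f_2]_k\le C[f_1]_k$. Also $\Pi f_2=-\Pi f_1$ by \eqref{normal}, so $[\Pi f_2]_k\le C[f_1]_k$. Thus $[f]_k\le C\|f(0)\|_k+C\eta_0[f]_k$, and we take $\eta_0$ small.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $w$ be admissible and $k>5+\g$. Let $F=\mu+f$ be a global mild solution with $\|F(t)\|_w\le C_1$ and $\|f(t)\|_k\le C_1e^{-\lambda t}$. Then $\|f(t)\|_w\le Ce^{-\lambda t}$, where $C=C(B,w,k,C_1)$.
\end{proposition}

\begin{proof}
We have $\nu_{|f|}\le C\bar\nu\|f\|_k$. So by \eqref{bil}, the source in \eqref{feq} satisfies
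\[
w|\Sigma|\le(\theta\bar\nu+C)\|f\|_w+C\bar\nu\|f\|_k .
\]
Fix $\theta'\in(\theta,1)$. Choose $R$ so that $\theta\bar\nu+C\le\theta'(\bar\nu-\lambda)$ and $\bar\nu\ge2\lambda$ for $|v|>R$. For these velocities, \eqref{comp} gives
\[
e^{\lambda t}w|f|\le\max\{\|f(0)\|_w,\ \theta'[f]_w+C[f]_k\}.
\]
For $|v|\le R$ we have $e^{\lambda t}w|f|\le C[f]_k$. Hence $[f]_w\le C$, uniformly in $T$.
\end{proof}

\section{Proof of Main Theorems}

\subsection{Proof of Theorems \ref{thm:cont} and \ref{thm:main}}

Let $m$ be the order of $w$ in the polynomial case, and let $m=m_\kappa$ otherwise. Proposition~\ref{prop:local} and Lemma~\ref{lem:Lu} give a maximal solution $F$ on $[0,T^*)$ that is bounded on compact subintervals. Every dissipative mild solution coincides with it on $[0,T^*)$. If $T^*<\infty$, then $\|F(t)\|_m$ is unbounded. On each $[0,T]\subset[0,T^*)$ the density is bounded, so Propositions~\ref{prop:uniform} and~\ref{prop:stretched} apply. They give all the remaining statements of Theorem~\ref{thm:cont}.

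Under the hypotheses of Theorem~\ref{thm:main}, the given solution equals the maximal one on $[0,T^*)$, which therefore satisfies \eqref{density}. Hence $T^*=\infty$ and $\sup_t\|F(t)\|_w\le C$. Uniqueness, the conservation laws and the entropy inequality follow from Section~2.

Fix $k\in(5+\g,m)$. Since $\|f\|_k\le\|f\|_{L^\infty}^{1-k/m}\|f\|_m^{k/m}$, Proposition~\ref{prop:small} gives a time $T_1=T_1(B,w,A,M)$ after which $\|f(t)\|_k\le\eta_0$. Proposition~\ref{prop:pert}, started at $T_1$, gives $\|f(t)\|_k\le Ce^{-\lambda t}$ for all $t\ge0$. Proposition~\ref{prop:transfer} then proves \eqref{decay}. \qed

\subsection{Proof of Theorem \ref{thm:1d}}

Take $m>6$ as above. By uniqueness, $F$ depends on $x$ only through $x_1$, which we now call $x$. It suffices to bound $\|F(t)\|_m$ uniformly in time, because Theorem~\ref{thm:main} then applies. For $g\ge0$ put $J_g(v)=\int|u_1-v_1|g(u)\,du$.

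We use four facts from Zhu \cite{Zhu}. They are stated there for $b=1/(4\pi)$, and apply to $4\pi bF$. The constants depend only on $B$, $m$ and $H_0$, and $I$ denotes a time interval.
\begin{itemize}
\item[(a)] $\|F(t)\|_m\le e^{C(1+t-s)}\|F(s)\|_m$ for $s\le t$ \cite[Theorem~1.1]{Zhu}. In particular $T^*=\infty$.
\item[(b)] $\int_I\iint\nu_FF\le C(1+|I|)$ \cite[Lemma~3.2 and the proof of Lemma~3.1]{Zhu}.
\item[(c)] $Q^+(g,g)\le C\|g\|_{L^\infty}(\nu_gJ_g)^{1/2}$ \cite[proof of Lemma~4.1]{Zhu}.
\item[(d)] If $g\ge0$ solves $(\partial_s+u_1\partial_x)g=e$, then along almost every line $x_s=x+sv_1$,
\[
\Big|\int_IJ_g(s,x_s,v)\,ds-\int_I\int_{\T}J_g(s,y,v)\,dyds\Big|\le\sup_I\|g\|_{L^1}+\int_I\|e\|_{L^1}
\]
\cite[Lemma~2.2]{Zhu}.
\end{itemize}
For $\g=1$, the function $\phi_f$ in \eqref{polar} satisfies $\phi_f^2\le C\|f\|_{L^\infty}\int f(v+r\omega)r^3dr$. By the Cauchy--Schwarz inequality,
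\begin{equation}\label{CS}
Q^+(f,g)\le C\big(\|f\|_{L^\infty}\|g\|_{L^\infty}\nu_f\nu_g\big)^{1/2}.
\end{equation}

Let $I=[t-S,t]\subset[0,\infty)$ and $N=\sup_I\|F\|_m$. As in \eqref{defect}, (b) gives
\[
\delta:=\int_I\|Q(F,F)\|_{L^1}\le C(1+S)^{1/2}\Big(\int_I\mathcal D\Big)^{1/2}.
\]
Assume that $\delta\le1$. Below, time integrals of $\nu_F$ and $J_g$ are taken along the characteristic that ends at $(t,x,v)$. By \eqref{bulk}, $\int_\T J_F\,dy\ge c$ for every $v$. Since $\nu_F\ge cJ_F$, fact (d) with $g=F$ gives
\[
\int_I\nu_F\ge cS-C .
\]
In Duhamel's formula we shall use
\[
\int_Ie^{-\int_s^t\nu_F}\nu_F\,ds\le1,\qquad
\int_Ie^{-\int_s^t\nu_F}(\nu_FJ_g)^{1/2}ds\le\Big(\int_IJ_g\Big)^{1/2}.
\]

First let $|v|\ge R\ge R_0$, and put $g=F\one_{|u|>\e|v|}$. Lemma~\ref{lem:slow} and (c) give
\[
\av v^mQ^+(F,F)\le\theta N\nu_F+CN(\nu_FJ_g)^{1/2}.
\]
Energy conservation and (d) give $\int_IJ_g\le C(1+S)/R+\delta$. Therefore
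\[
\av v^mF(t,x,v)\le N\Big[e^{C-cS}+\theta+C\big((1+S)/R+\delta\big)^{1/2}\Big].
\]

Next let $|v|\le R$, and put $g=(F-L)_+$ with $L\ge3$. By \eqref{CS} and (c),
\[
Q^+(F,F)\le2Q^+(F-g,F)+Q^+(g,g)\le C(LN)^{1/2}\nu_F+CN(\nu_FJ_g)^{1/2}.
\]
Lemma~\ref{lem:H} gives $\|g\|_{L^1}\le H_0/\log L$, and hence $\iint|u|g\le C(\log L)^{-1/2}$. The function $g$ solves the transport equation with source $Q(F,F)\one_{F>L}$. So (d) gives $\int_IJ_g\le C(1+S)R(\log L)^{-1/2}+\delta$. Therefore
\[
\av v^mF(t,x,v)\le Ne^{C-cS}+C\av R^m\Big[(LN)^{1/2}+N\big((1+S)R(\log L)^{-1/2}+\delta\big)^{1/2}\Big].
\]

Choose $S$ large, then $R$ large, then $L$ large, and finally require $\delta$ to be small. None of these choices involves $N$. Applying Young's inequality to the term $(LN)^{1/2}$, we find $d>0$ such that
\[
\int_{t-S}^t\mathcal D\le d\quad\Longrightarrow\quad\|F(t)\|_m\le\tfrac12(1+\theta)\sup_{[t-S,t]}\|F\|_m+C .
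\]

Let $N_j=\sup_{[0,jS]}\|F\|_m$ for $j\ge1$. If the dissipation on $[(j-1)S,(j+1)S]$ is at most $d$, the last implication gives $N_{j+1}\le\max\{N_j,C\}$. This condition fails for at most $2H_0/d$ indices $j$. For each of them, (a) gives $N_{j+1}\le CN_j$. Since $N_1\le C$ by (a), we conclude that $\sup_jN_j\le C(B,w,A)$. \qed

\appendix
\section{Local theory}

\begin{proposition}\label{prop:local}
Let $m>5+\g$, $F_0\ge0$ and $\|F_0\|_m\le A$. There is a mild solution on $[0,t_0]$, where $t_0=c(B,m)/A$, such that $\|F(t)\|_m\le2A$.
\end{proposition}

\begin{proof}
We first use the truncated kernel $B^{(n)}$. Starting from $F^0=0$, define
\[
(\Tr+\nu_{F^j})F^{j+1}=Q^+(F^j,F^j),\qquad F^{j+1}(0)=F_0 .
\]
The iterates are nonnegative. If $\|F^j\|_m\le2A$ on $[0,t_0]$, then \eqref{bil} and \eqref{comp} give
\[
\|F^{j+1}(t)\|_m\le\max\{A,2\theta A\}+CA^2t\le2A ,
\]
provided that $c$ is small. This choice of $c$ does not depend on $n$. For the truncated kernel, $\nu_g\le C_n\|g\|_m$ when $g\ge0$. So the gain and loss operators are bounded bilinear maps for $\|\cdot\|_m$, and
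\[
\|(F^{j+1}-F^j)(t)\|_m\le C_nA\int_0^t\|(F^j-F^{j-1})(s)\|_m\,ds .
\]
The iterates therefore converge to a solution $F_n$ with $\|F_n(t)\|_m\le2A$. It conserves mass and energy.

For $n'>n$, the function $F_n$ solves the equation with kernel $B^{(n')}$ up to an error $e$, and
\[
\|e\|_{L^1_2}\le CA^2\iint_{|v-v_*|>n}|v-v_*|^\g\av v^{2-m}\av{v_*}^{-m}\,dvdv_* .
\]
The right side tends to zero as $n\to\infty$, since $m>5+\g$. By Lemma~\ref{lem:Lu}, $F_n$ converges in $L^\infty(0,t_0;L^1_2)$. Together with the uniform bound, this makes the collision terms converge in $L^1$. The limit is the required solution.
\end{proof}

\end{document}
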